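\documentclass[english]{IEEEtran}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Sn}{\mathbb{S}_n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{Codes in the Ulam and Levenshtein Metrics Beyond the Gilbert--Varshamov Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study permutation codes of length $n$ and minimum Ulam distance $t+1$, which protect rank modulation against arbitrary charge drops. Their optimal redundancy is known to lie between $t\log n$ and $2t\log n$, up to lower order terms, and the upper value comes from the Gilbert--Varshamov bound. We show that this value is too large by a constant factor: there are codes of redundancy $\frac{47}{24}t\log n+O(t\log 2t)$. The same method gives $q$-ary codes that correct $t$ deletions with redundancy $\frac74 t\log n+O(t\log(qt\log n))$, where the best published coefficient of $\log n$ is $2t-1$. Both families are obtained by placing algebraic codes on small random parts of the space and gluing them together. The proofs establish existence and do not provide efficient algorithms.
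\end{abstract}

\section{Introduction}

Rank modulation stores data in a flash memory as the ranking of the charges of $n$ cells~\cite{JMSB}. A cell that loses much of its charge leaves its place in the ranking and reappears further down. Farnoud, Skachek and Milenkovic~\cite{FSM} modeled such an event as a \emph{translocation}. They identified the resulting distance between permutations as the Ulam distance, which is $n$ minus the length of a longest common subsequence. A code of minimum Ulam distance $t+1$ corrects $\lfloor t/2\rfloor$ translocations, and it is the same thing as a permutation code that corrects $t$ deletions. For the largest size of such a code they proved
\begin{equation}\label{eq:FSM}
\frac{(n-t)!}{\binom nt}\le A_\circ(n,t+1)\le (n-t)!\,.
\end{equation}
These bounds determine the asymptotic rate. At high rates, however, they leave the redundancy $\log(n!/A_\circ(n,t+1))$ anywhere between about $t\log n$ and $2t\log n$.

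The gap has been closed only for $t=1$, where Levenshtein's perfect codes meet the upper bound in~\eqref{eq:FSM}~\cite{Lev92}. Later work gave sharper bounds for particular parameters~\cite{GLRS} and explicit codes of large relative distance~\cite{GHK}. For fixed $t\ge2$, the best published existence bound that we know is $\Omega_t(n!\log n/n^{2t})$. It is due to Wang, Nguyen, Chee and Vu~\cite{WNCV}, who used the method of Jiang and Vardy~\cite{JV}. It gains a logarithmic factor over the Gilbert--Varshamov (GV) bound on the left of~\eqref{eq:FSM}, and leaves the coefficient $2t$ unchanged.

The same gap for binary deletion codes goes back to Levenshtein's work of 1965~\cite{Lev66}. Alon, Bourla, Graham, He and Kravitz gained a logarithmic factor in the code size~\cite{ABGHK}. Recently, En Gad lowered the coefficient from $2t$ to $2t-1$ over every fixed alphabet, first existentially~\cite{EG1} and then explicitly~\cite{EG2}. Both papers leave open whether a smaller coefficient is possible.

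We show that the GV redundancy can be reduced by a constant factor in both problems. Theorem~\ref{thm:ulam} gives permutation codes of redundancy
\[
\tfrac{47}{24}\,t\log n+O(t\log 2t).
\]
This improves the exponent of~\cite{FSM,WNCV} for every fixed $t\ge2$, by an amount proportional to $t$. A constant factor is still gained for $t$ as large as a small power of $n$. Theorem~\ref{thm:words} gives $q$-ary $t$-deletion codes of redundancy
\[
\tfrac74\,t\log n+O\bigl(t\log(qt\log n)\bigr).
\]
This improves the coefficient of~\cite{EG1,EG2} for every fixed $t\ge5$. The codes in those two papers also correct substitutions, which we do not consider. In neither problem do we reach the lower bound $t\log n$.

To use an algebraic code against deletions, one would like coordinates in which each error changes a single entry. We set up such coordinates on small parts of the space only. A \emph{frame} is a noisy description of a word, relative to which the word has sparse and well separated defects. The words that share a frame have suitable coordinates, and we place a Reed--Solomon or BCH code on them. We then take the union of these local codes over many random frames. To avoid conflicts between frames, each frame forbids all words that it describes almost as well as its own codewords. For a typical confusable pair, this protection fails only when many of the errors fall next to defects. Moreover, it must fail for the frames of \emph{both} words, which squares the failure probability.

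Several ingredients have precedents. A GV bound that assembles a code from random independent sets, in place of single words, is given by Cullina, Dalai and Polyanskiy~\cite{CDP}. There each set excludes its entire neighborhood, whereas Proposition~\ref{prop:glue} excludes only part of it and uses both ends of each remaining edge. Comparing distributions through a common Poisson process is familiar from one-shot information theory~\cite{LA}. Marking positions by classes of symbols underlies the interleaved codes of~\cite{FSM} and synchronization strings~\cite{HS}. Cosets of linear codes are used for permutation codes in~\cite{MN}, and the restriction to words without long repeats is used in~\cite{ABGHK,EG1}.

Section~\ref{sec:defs} introduces alignments and scripts. Section~\ref{sec:bounds} proves a general lower bound on the size of codes. It is applied to permutations in Section~\ref{sec:ulam} and to $q$-ary words in Section~\ref{sec:words}. Section~\ref{sec:conclusion} discusses what remains open.

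\section{Basic Definitions}\label{sec:defs}

Let $n>t\ge1$. We write $[n]=\{1,\ldots,n\}$, and logarithms are binary. A \emph{word} is either a permutation in $\Sn$, listed as $(\pi(1),\ldots,\pi(n))$, or an element of $[q]^n$ with $q\ge2$. This section and the next treat the two settings together. Two distinct words are \emph{confusable} if they have a common subsequence of length $n-t$. A \emph{code} is a set of words with no confusable pair. The codes in $\Sn$ are exactly the sets of minimum Ulam distance at least $t+1$.

Each setting will come with an integer $D\ge t+1$ and a number $s$ with $1\le s\le n^{1/4}$. We write $u\lesssim v$ if
\[
u\le (qD)^{ct}\,v
\]
for an absolute constant $c$, where $q$ is read as $1$ for permutations. All constants in $O(\cdot)$ without a subscript are absolute.

\subsection{Alignments}

We append to every word a \emph{sentinel} position $n+1$.

\begin{defn}
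For each unordered confusable pair $\{x,y\}$, fix $t$ positions of $x$ and $t$ positions of $y$, all in $[n]$, whose deletion leaves the same sequence. These $2t$ positions are the \emph{ends}. All other positions, including the sentinels, are \emph{kept}. The $i$th kept position of either word has \emph{rank} $i$, and the two positions of rank $i$ are \emph{matched}.

The \emph{gap} of an end is the number of kept positions that precede it in its word. An end is \emph{crowded} if its gap is within $4D+2$ of the gap of another end, of either word. Otherwise it is \emph{isolated}. The number of crowded ends is denoted by $k(x,y)$.
\end{defn}

We list the gaps of the ends as $g_1\le\cdots\le g_{2t}$, and call a difference $g_{i+1}-g_i$ \emph{short} if it is at most $4D+2$.

\begin{lem}\label{lem:count}
For each word $x$, the number of confusable words $y$ with at least $m$ short differences is $\lesssim n^{2t-m}$. In particular, the number with $k(x,y)=k$ is $\lesssim n^{2t-k/2}$.
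\end{lem}

\begin{proof}
Choose which differences are short, in at most $4^t$ ways. Each short difference has $4D+3$ possible values. Each other difference, and $g_1$, has at most $n$. Hence there are $\lesssim n^{2t-m}$ lists of gaps. The word $y$ is then determined by assigning the gaps to the two words, in at most $4^t$ ways, and choosing the symbols at the ends of $y$, in at most $t!$ or $q^t$ ways. For the last claim, every crowded end takes part in a short difference, and a difference involves two ends.
\end{proof}

\subsection{Scripts}

A script will record how a word differs from a frame. Fix a finite set of \emph{letters} with positive weights, of three kinds:
\begin{itemize}
\item one \emph{trivial} letter, of weight $1$;
\item \emph{simple} letters, of total weight at most $b/s$;
\item \emph{compound} letters, of total weight at most $b/s^2$.
\end{itemize}
Here $1\le b\le(qD)^{O(1)}$.

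\begin{defn}
A \emph{script} $\omega$ assigns a letter to each position in $[n+1]$. Its weight $w(\omega)$ is the product of the weights of its letters. A \emph{defect} is a position with a nontrivial letter. The script is \emph{legal} if every defect carries a simple letter and any two defects are more than $D$ apart. To \emph{reset} a position is to give it the trivial letter. We let $\nu(\omega)$ be the least number of resets that make $\omega$ legal.
\end{defn}

Let $\Lambda$ be the total weight of the legal scripts. A \emph{random legal script} equals a given legal $\omega$ with probability $w(\omega)/\Lambda$.

\begin{lem}\label{lem:scripts}
The following hold.
\begin{enumerate}
\item For an integer $r\ge0$, a random legal script has at least $r$ defects in a given set $J$ with probability at most $(b|J|/s)^r$.
\item For real $a$ with $0\le a\le t$,
\[
\sum_{\omega:\ \nu(\omega)\le a}w(\omega)\lesssim \Lambda\,(n/s^2)^a .
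\]
\end{enumerate}
\end{lem}

\begin{proof}
Resets preserve legality. Therefore $r$ prescribed positions are all defects with probability at most $(b/s)^r$, and the first claim follows by the union bound.

Put $N=n+1$, and let $m$ be the number of defects of a random legal script. Expand $m^j$ as a sum over $j$-tuples of positions, and group the tuples by their pattern of equalities. For $1\le j\le t$ this gives
\begin{equation}\label{eq:moment}
\E\, m^j\le j^j(bN/s)^j .
\end{equation}

Suppose that $\nu(\omega)=j$, and let $\omega^0$ be a legal script obtained from $\omega$ by $j$ resets. Each reset position carries a compound letter in $\omega$ or lies within distance $D$ of a defect of $\omega^0$, since otherwise that reset could be omitted. If $\omega^0$ has $m$ defects, the scripts $\omega$ that lead to it thus have total weight at most
\[
w(\omega^0)\left(\frac{bN}{s^2}+\frac{2Dmb}{s}\right)^j .
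\]
By~\eqref{eq:moment}, the sum over $\omega^0$ is $\lesssim\Lambda(n/s^2)^j$. Summing over $j\le a$ and using $n\ge s^2$ proves the second claim.
\end{proof}

Next, consider a confusable pair $(x,y)$. We shall convert scripts for $x$ into scripts for $y$ by changing one letter for each end. The \emph{site} of an end of $y$ is that end itself. The site of an end of $x$ with gap $g$ is the kept position of rank $g+1$ in $y$.

\begin{defn}\label{def:follows}
A script $\omega'$ for $y$ \emph{follows} a script $\omega$ for $x$ if:
\begin{enumerate}
\item at every kept position of $y$ that is not a site, $\omega'$ has the letter that $\omega$ has at the matched position;
\item whenever $\omega$ is trivial at an isolated end of $x$ and at the next kept position, $\omega'$ has a simple letter at the site of that end.
\end{enumerate}
\end{defn}

Let $J$ consist of the ends of $x$ and of the kept positions of $x$ whose rank is within $D+1$ of the gap of some end. Then $|J|\le t+2t(2D+3)$. Let $X$ be the number of defects of $\omega$ in $J$. Let $Y$ be the number of isolated ends of $y$ at which $\omega'$ has a compound letter.

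\begin{lem}\label{lem:resets}
If $\omega$ is legal and $\omega'$ follows $\omega$, then
\[
\nu(\omega')\le k(x,y)+X+Y .
\]
\end{lem}

\begin{proof}
In $\omega'$, reset the sites of the crowded ends and the $Y$ ends just described. For each defect of $\omega$ in $J$, reset the matched position if the defect is kept, and its site if the defect is an end.

Every remaining defect carries a simple letter. It is either \emph{old}, meaning that it is matched to a defect of $\omega$ outside $J$, or the site of an isolated end. We check the distances.

Take two old defects of ranks $i<i'$. If no end has its gap in $[i,i')$, their distance is the same in $x$ and $y$. Otherwise $i'-i>D$, by the definition of $J$. Next, the site of an end with gap $g$ comes after the first $g$ kept positions, and no later than the kept position of rank $g+1$. It is therefore more than $D$ away from every old defect, whose rank differs from $g$ by at least $D+2$. For the same reason, the sites of two isolated ends are more than $D$ apart. The resulting script is legal.
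\end{proof}

\section{Bounds on the Size of Codes}\label{sec:bounds}

\subsection{Gluing Local Codes}

We first state the gluing step for an arbitrary graph. The elements of $Z$ play the role of frames.

\begin{prop}\label{prop:glue}
Let $G$ be a graph on a finite set $\Omega$, and let $Z$ be a finite set. For each $x\in\Omega$, let $Q_x$ be a probability distribution on $Z$, and let $W_x:Z\to[0,\infty)$. Put
\begin{align*}
\Omega_z&=\{x\in\Omega: Q_x(z)>0\},\\
\eta(x,y)&=Q_x\bigl(\{z: W_y(z)<Q_x(z)\}\bigr).
\end{align*}
Suppose that $K,R\ge1$ and $\Delta\ge0$ satisfy the following.
\begin{enumerate}
\item Each $\Omega_z$ has a random independent subset $I_z$ with $\Pr[x\in I_z]\ge1/K$ for all $x\in\Omega_z$.
\item For all $x$, $\sum_z W_x(z)\le R$.
\item For all $x$, $\sum_{y\sim x}\eta(x,y)\,\eta(y,x)\le\Delta$.
\end{enumerate}
Then $G$ has an independent set of size at least
\[
\frac{|\Omega|}{12\,(KR+\Delta)} .
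\]
\end{prop}

\begin{proof}
By discarding elements at random, we may assume that $\Pr[x\in I_z]=1/K$ for $x\in\Omega_z$. Put $\theta=1/(4(KR+\Delta))$. For each $z$, take an independent Poisson process of rate $\theta K$ on $(0,1]$, and mark each of its points $\lambda$ with an independent copy $I$ of $I_z$. This gives a Poisson process of triples $(z,\lambda,I)$.

A triple \emph{proposes} $x$ if $\lambda\le Q_x(z)$ and $x\in I$. It \emph{covers} $x$ if $\lambda\le\max\{Q_x(z),W_x(z)\}$. We \emph{accept} $x$ if exactly one triple covers $x$, and that triple proposes $x$.

The expected number of triples that propose $x$ is $\theta$. All of them cover $x$, and the expected number of triples that cover $x$ is some $\mu\le\theta K(1+R)\le1/2$. Hence $x$ is accepted with probability $\theta e^{-\mu}>\theta/2$.

Suppose that two adjacent vertices $x,y$ are both accepted. They are proposed by different triples, since every mark is an independent set. The triple $(z,\lambda,I)$ that proposes $x$ therefore does not cover $y$, and so
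\[
W_y(z)<\lambda\le Q_x(z).
\]
The expected number of triples that propose $x$ and satisfy $W_y(z)<Q_x(z)$ is $\theta\eta(x,y)$. The same holds with $x$ and $y$ exchanged. In a Poisson process, the expected number of ordered pairs of distinct points lying in two given sets is the product of the expected numbers of points in those sets. Thus
\[
\Pr[x\text{ and }y\text{ are accepted}]\le\theta^2\eta(x,y)\,\eta(y,x).
\]

The expected number of edges between accepted vertices is at most $\theta^2\Delta|\Omega|/2\le\theta|\Omega|/8$. Deleting one vertex from each such edge leaves an independent set of expected size at least $3\theta|\Omega|/8$, which exceeds the stated bound.
\end{proof}

\subsection{Frames from Scripts}

\begin{defn}\label{def:system}
A \emph{frame system} on a set $\Omega$ of words consists of a set of letters, a finite set of \emph{seeds}, and a map that assigns a frame $\Phi(x,\omega,\chi)$ to each $x\in\Omega$, script $\omega$ and seed $\chi$. We let $\Omega_z$ be the set of $x\in\Omega$ such that $\Phi(x,\omega,\chi)=z$ for some legal $\omega$ and some $\chi$.

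The system has \emph{exponent} $f\ge0$ if, for every confusable pair $(x,y)$ in $\Omega$, one can assign a script $\omega'$ to each legal $\omega$ and seed $\chi$ so that:
\begin{enumerate}
\item[(T1)] $\omega'$ follows $\omega$, and $\Phi(y,\omega',\chi)=\Phi(x,\omega,\chi)$;
\item[(T2)] $w(\omega)\lesssim s^{ft}w(\omega')$, and for fixed $\chi$ each $\omega'$ arises from $\lesssim1$ scripts $\omega$;
\item[(T3)] for fixed $\omega$ and a uniformly random seed, $\Pr[Y\ge r]\le(t/s)^r$ for all integers $r\ge0$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:main}
Consider a frame system of exponent $f$ on $\Omega$. Suppose that each $\Omega_z$ contains a random code that includes each word of $\Omega_z$ with probability at least $1/K$. Then, for every real $a$ with $0\le a\le t$, there is a code $C\subseteq\Omega$ with
\begin{equation}\label{eq:main}
\frac{|\Omega|}{|C|}\lesssim K s^{ft}\Bigl(\frac{n}{s^2}\Bigr)^{a}+\frac{n^{2t}}{s^{2a}} .
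\end{equation}
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:glue} to the graph of confusable pairs. Let $Q_x$ be the distribution of $\Phi(x,\omega,\chi)$ for a random legal script $\omega$ and an independent uniform seed $\chi$. The two definitions of $\Omega_z$ then agree.

By (T2), there is a number $B$ with $1\le B\lesssim1$ such that, for every confusable pair and every seed, the scripts $\omega$ that lead to a given $\omega'$ have total weight at most $Bs^{ft}w(\omega')$. Define
\[
W_y(z)=\frac{2Bs^{ft}}{\Lambda}\;\E_\chi\!\!\sum_{\substack{\omega':\ \nu(\omega')\le a\\ \Phi(y,\omega',\chi)=z}}\!\! w(\omega') .
\]
By Lemma~\ref{lem:scripts}, we may take $R\lesssim s^{ft}(n/s^2)^a$.

Fix a confusable pair $(x,y)$ and put $k=k(x,y)$. Let $Q^*(z)$ be the probability that $\Phi(x,\omega,\chi)=z$ and that the assigned script satisfies $\nu(\omega')\le a$. By (T1) and the choice of $B$, we have $W_y(z)\ge2Q^*(z)$. So $W_y(z)<Q_x(z)$ implies $Q_x(z)<2(Q_x(z)-Q^*(z))$. Summing over these $z$ and using Lemma~\ref{lem:resets} gives
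\[
\eta(x,y)\le2\Pr[\nu(\omega')>a]\le2\Pr[X+Y>a-k].
\]
The variable $X$ depends only on $\omega$. For integers $0\le r\le t+1$, Lemma~\ref{lem:scripts} and (T3) therefore yield
\[
\Pr[X+Y\ge r]\le\sum_{i=0}^r\Bigl(\frac{b|J|}{s}\Bigr)^i\Bigl(\frac ts\Bigr)^{r-i}\lesssim s^{-r}.
\]
If $k\le a$, taking $r=\lfloor a\rfloor+1-k$ shows that
\[
\eta(x,y)\lesssim s^{k-a}.
\]
For $k>a$ this bound is trivial. It also holds for $\eta(y,x)$, because $k(y,x)=k(x,y)$. By Lemma~\ref{lem:count} and $s^2\le n^{1/2}$,
\[
\sum_{y\sim x}\eta(x,y)\,\eta(y,x)\lesssim\sum_{k=0}^{2t}n^{2t-k/2}s^{2k-2a}\lesssim\frac{n^{2t}}{s^{2a}} .
\]
Proposition~\ref{prop:glue} now gives~\eqref{eq:main}.
\end{proof}

\section{Codes in the Ulam Metric}\label{sec:ulam}

We state the result for permutations first. Its proof follows the description of the frames and three lemmas.

\begin{thm}\label{thm:ulam}
There is an absolute constant $c$ such that, for all $n>t\ge1$,
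\[
A_\circ(n,t+1)\ge\frac{n!}{(2t)^{ct}\,n^{47t/24}} .
\]
\end{thm}

Taking $t=2e$ gives the following consequence. The corresponding GV redundancy is $4e\log n+O_e(1)$.

\begin{cor}
For every fixed $e\ge1$, there are rank modulation codes that correct $e$ arbitrary translocations with redundancy at most $\frac{47}{12}e\log n+O_e(1)$.
\end{cor}

\subsection{Frames for Permutations}

Let $\Omega=\Sn$, $D=4(t+1)$, $M=2D+1$ and $s=\lfloor n^{1/12}\rfloor$. The sentinel position holds the symbol $n+1$.

Informally, a frame is a row of colored slots together with a coloring of the symbols. Most symbols of the permutation occupy consecutive slots of their own color. A few slots are skipped, and a few symbols sit between slots.

There are two types of letters, each with a parameter $v\in\{0,\ldots,2t+1\}$ that counts skipped slots:
\begin{itemize}
\item \emph{regular} letters $(v)$, of weight $s^{-v}$;
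\item \emph{extra} letters $(v,d,\gamma)$, where $d\in\{-D,\ldots,D\}$ and $\gamma\in\Z_s$, of weight $s^{-v-2}$.
\end{itemize}
The trivial letter is $(0)$. The simple letters are $(1)$ and the letters $(0,d,\gamma)$ with $\gamma\ne0$. Their total weight is at most $(M+1)/s$. All other letters are compound, and their total weight is at most $(2t+M+(2t+1)M)/s^2$. We may therefore take $b=O(D^2)$.

A script defines a \emph{counter} at each position. Put $h_0=0$. If the $i$th letter has parameter $v$, put $h_i=h_{i-1}+v+1$ when it is regular, and $h_i=h_{i-1}+v$ when it is extra.

A seed is a sequence $\chi=(\chi_m)$ of elements of $\Z_s$, indexed by $-D\le m\le(2t+2)(n+1)+D$. Given $\pi$, $\omega$ and $\chi$, the symbol $\pi(i)$ receives the \emph{color}
\[
\kappa(\pi(i))=\bigl((h_i+d)\bmod M,\ \ \chi_{h_i+d}+\gamma\bigr)\in\Z_M\times\Z_s .
\]
Here $d$ and $\gamma$ are taken from the $i$th letter if it is extra, and $d=\gamma=0$ if it is regular. The frame is
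\[
\Phi(\pi,\omega,\chi)=(\chi,\kappa).
\]
We stress that $\kappa$ is a function of the symbols, so the frame does not list their positions. For a given counter and seed, each color is produced by exactly one pair $(d,\gamma)$.

\begin{lem}\label{lem:ulam-transfer}
This frame system has exponent $3$.
\end{lem}

\begin{proof}
Let $\pi$ and $\sigma$ be confusable. The ends of $\pi$ and the ends of $\sigma$ hold the same $t$ symbols, which we call the \emph{movers}. The other symbols are \emph{kept}. Given a legal script $\omega$ for $\pi$ and a seed $\chi$, define a script $\omega'$ for $\sigma$ as follows.
\begin{itemize}
\item A kept symbol retains its letter, except that $v$ is increased by the total advance of the counter at the movers that lie, in $\pi$, between it and the previous kept symbol (or the start).
\item A mover receives the extra letter $(0,d,\gamma)$ that reproduces its color.
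\end{itemize}
The new values of $v$ are at most $2t+1$. Every kept symbol has the same counter in both scripts, so all colors are preserved. Both conditions of Definition~\ref{def:follows} hold, the simple letter in the second being $(1)$. This proves (T1).

A mover with the regular letter $(v)$ has weight $s^{-v}$ in $\omega$. It has weight $s^{-2}$ in $\omega'$, and it lowers the weight of the next kept symbol by the factor $s^{-v-1}$. The net factor is $s^{-3}$. For a mover with an extra letter, the net factor is $1$. Hence $w(\omega)\le s^{3t}w(\omega')$. Furthermore, $\omega$ is determined by $\omega'$, $\chi$, and the types and parameters $v$ of the movers in $\omega$. Indeed, these data give all counters and all colors. Since $\omega$ is legal, there are at most $3^t$ possibilities. This proves (T2).

For (T3), fix $\omega$. Let $H(g)$ be the counter of the kept symbol of rank $g$, with $H(0)=0$. Two consecutive kept symbols are at most $t+1\le D$ apart in $\pi$, so they are not both extra. Thus $H$ is nondecreasing, and
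\begin{equation}\label{eq:H}
H(g+2)\ge H(g)+1 .
\end{equation}
The color of a mover $u$ has the form $(m_u\bmod M,\ \chi_{m_u}+\gamma_u)$, where $m_u$ and $\gamma_u$ depend only on $\omega$. If $u$ has gap $g'$ in $\pi$, then
\begin{equation}\label{eq:mu}
H(g')-D\le m_u\le H(g'+1)+D .
\end{equation}
If $u$ has gap $g$ in $\sigma$, its counter in $\omega'$ is $H(g)$. Let $m'_u$ be the unique integer within $D$ of $H(g)$ that is congruent to $m_u$ modulo $M$. The new letter of $u$ is compound exactly when
\begin{equation}\label{eq:coincide}
\chi_{m'_u}=\chi_{m_u}+\gamma_u .
\end{equation}
The gap of an isolated end differs from every other gap by at least $4D+3$. By~\eqref{eq:H} and~\eqref{eq:mu}, the indices $m'_u$ that belong to isolated ends of $\sigma$ are distinct from each other and from $m_{u'}$ for every mover $u'$. The corresponding events~\eqref{eq:coincide} are therefore independent, and each has probability $1/s$. There are at most $t$ of them, which proves (T3).
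\end{proof}

\subsection{Reed--Solomon Codes Within a Frame}

Fix a frame $z=(\chi,\kappa)$. For each $\pi\in\Omega_z$, fix a legal script that produces $z$. If the symbol $u$ has counter $h$ in this script, its \emph{label} is
\[
\ell_\pi(u)=\begin{cases}2h,&\text{if $u$ has a regular letter,}\\ 2h+1,&\text{if $u$ has an extra letter.}\end{cases}
\]
Starting from $0$, the labels increase along $\pi$ in steps of size $1$, $2$ or $4$. In particular, the vector $\ell_\pi=(\ell_\pi(u))_{u\in[n]}$ has entries in $[4n]$ and determines $\pi$. The neighbors of an extra symbol are regular, and their labels differ from its label by $1$.

The next lemma shows that moving some symbols leaves the labels of the other symbols unchanged, with one kind of exception.

\begin{lem}\label{lem:labels}
Let $\pi,\sigma\in\Omega_z$ be confusable, and let $u\in[n]$ be the kept symbol of rank $i$. If $\ell_\pi(u)\ne\ell_\sigma(u)$, then both $i-1$ and $i$ are gaps of ends.
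\end{lem}

\begin{proof}
Let $\delta_j$ be the value of $\ell_\sigma-\ell_\pi$ at the kept symbol of rank $j$, and put $\delta_0=0$. Then $|\delta_j-\delta_{j-1}|\le4(t+1)=D$. We claim that each kept symbol is either extra in both scripts, or regular in both with the same label.

We use induction on the rank $j$. Two consecutive kept symbols are not both extra, so the induction hypothesis gives $\delta_{j-1}=0$ or $\delta_{j-2}=0$. Hence $|\delta_j|\le2D$, and the two counters of the symbol of rank $j$ differ by at most $D$. If the symbol is regular in both scripts, its color shows that the counters are congruent modulo $M$, so they are equal. Suppose instead that it is regular with counter $h$ in one script, and has the letter $(0,d,\gamma)$ and counter $h'$ in the other. The first coordinate of its color gives $h\equiv h'+d\pmod M$. Since $|h-h'-d|<M$, we have $h=h'+d$. The second coordinate then gives $\gamma=0$, which contradicts legality. This proves the claim.

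By symmetry, assume that $\ell_\pi(u)<\ell_\sigma(u)$. By the claim, both labels are odd. The successor of $u$ in $\pi$, which exists because of the sentinel, is regular and has label $\ell_\pi(u)+1<\ell_\sigma(u)$. If it were kept, it would have the same label in $\sigma$ and would precede $u$ there. This is impossible, so it is a mover, with gap $i$ in $\pi$.

Similarly, $\ell_\sigma(u)\ge3$, so $u$ has a predecessor in $\sigma$. This predecessor is regular and has label $\ell_\sigma(u)-1>\ell_\pi(u)$. If it were kept, it would follow $u$ in $\pi$. So it is a mover, with gap $i-1$ in $\sigma$.
\end{proof}

\begin{example}\label{ex:shift}
Suppose that $\pi$ begins with $(u_1,u,u_2,u_3)$ and labels $2,3,4,6$, while $\sigma$ begins with $(u_1,u_2',u,u_3)$ and labels $2,4,5,6$. The mover $u_2$ has left the second slot, and another mover $u_2'$ of the same color has entered it on the other side of $u$. The label of $u$ changes although $u$ is kept.
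\end{example}

Each exception forces two ends to be adjacent, so few pairs have many exceptions. We separate the pairs with few exceptions by the minimum distance of a Reed--Solomon code, and the others by randomizing its column multipliers.

\begin{lem}\label{lem:RS}
There is $K\lesssim n^{3t/2}$ such that each $\Omega_z$ contains a random code that includes each of its permutations with probability at least $1/K$.
\end{lem}

\begin{proof}
Put $T=t+\lfloor t/2\rfloor$. Call a confusable pair $\pi,\sigma\in\Omega_z$ \emph{distant} if $\ell_\pi$ and $\ell_\sigma$ differ in more than $T$ entries. At most $t$ of these entries belong to movers. By Lemma~\ref{lem:labels}, a distant pair therefore has at least $\lfloor t/2\rfloor+1$ differences $g_{j+1}-g_j$ equal to $1$. Since
\[
2t-\lfloor t/2\rfloor-1\le T,
\]
Lemma~\ref{lem:count} shows that each $\pi$ has at most $D^{c_0t}n^T$ distant partners, for an absolute constant $c_0\ge1$.

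By Bertrand's postulate, there is a prime $p=O(D^{c_0}n)$ with $p-1\ge2D^{c_0}n$. Note that $p>4n$. Choose $\beta_1,\ldots,\beta_n$ independently and uniformly from $\F_p\setminus\{0\}$, and define the syndrome
\[
S(\pi)=\sum_{u=1}^n\beta_u\,\ell_\pi(u)\,(1,u,\ldots,u^{T-1})\in\F_p^T .
\]
Any set of at most $T$ of the vectors $(1,u,\ldots,u^{T-1})$ is linearly independent. Hence a confusable pair that is not distant always has different syndromes.

For a distant pair, select $T$ entries in which the label vectors differ, and condition on the multipliers of all other entries. At most one choice of the remaining $T$ multipliers makes the syndromes equal. This has probability at most $(p-1)^{-T}$, and $(p-1)^T\ge2D^{c_0t}n^T$. Therefore, with probability at least $1/2$, no confusable partner of $\pi$ in $\Omega_z$ shares its syndrome.

Choose $S_0\in\F_p^T$ uniformly and independently. Take all $\pi\in\Omega_z$ with $S(\pi)=S_0$ that have no such partner. They form a code, and we may take $K=2p^T\lesssim n^{3t/2}$.
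\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ulam}]
By Lemmas~\ref{lem:ulam-transfer} and~\ref{lem:RS}, Proposition~\ref{prop:main} applies with $f=3$ and $K\lesssim n^{3t/2}$. Take $a=t/4$, and recall that $\frac12n^{1/12}\le s\le n^{1/12}$. The exponents of $n$ in the two terms of~\eqref{eq:main} are
\[
\frac{3t}2+\frac t4+\frac56\cdot\frac t4=\frac{47t}{24}
\quad\text{and}\quad
2t-\frac16\cdot\frac t4=\frac{47t}{24}.
\]
The factor hidden by $\lesssim$ is $D^{O(t)}=(2t)^{O(t)}$.
\end{proof}

\section{Codes in the Levenshtein Metric}\label{sec:words}

For $q$-ary words no colors are needed, and there is no analogue of Example~\ref{ex:shift}. This leads to a larger gain.

\begin{thm}\label{thm:words}
There is an absolute constant $c$ such that, for all $n>t\ge1$ and $q\ge2$, some code $C\subseteq[q]^n$ that corrects $t$ deletions has size
\[
|C|\ge\frac{q^n}{(qt\log n)^{ct}\,n^{7t/4}} .
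\]
\end{thm}

Such a code also corrects any combination of at most $t$ insertions and deletions~\cite{Lev66}.

\subsection{Frames for Words}

Let $L=\lceil2\log n\rceil$, $D=(2t+2)(L+1)$ and $s=n^{1/4}$. Let $\Omega$ be the set of words in $[q]^n$ in which no substring of length $L$ occurs twice. In a uniformly random word, the substrings of length $L$ at two given positions agree with probability $q^{-L}$, even when they overlap. Hence
\[
|\Omega|\ge\Bigl(1-\tbinom n2q^{-L}\Bigr)q^n\ge q^n/2 .
\]

A letter is a pair $(u,\mathrm{copy})$ or $(u,\mathrm{drop})$, where $u$ is a $q$-ary string of length at most $2t+1$. At position $i$ of a word $x$, the letter outputs $u$, followed by the $i$th symbol of $x$ if its flag is $\mathrm{copy}$. The sentinel holds no symbol, so its letter outputs only $u$. The frame $\Phi(x,\omega)$ is the concatenation of the outputs. There is a single seed, which we omit.

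The trivial letter is $(\emptyset,\mathrm{copy})$. The simple letters are $(\emptyset,\mathrm{drop})$ and the letters $(u,\mathrm{copy})$ with $|u|=1$, each of weight $1/s$. Every other letter is compound, of weight $(2q)^{-|u|}s^{-2}$. The compound letters have total weight at most $4/s^2$, so we may take $b=q+2$.

\begin{lem}\label{lem:word-transfer}
This frame system has exponent $2$.
\end{lem}

\begin{proof}
Let $x,y$ be confusable, and let $\omega$ be a legal script for $x$. In $\omega'$, each end of $y$ receives the letter $(\emptyset,\mathrm{drop})$. A kept position of rank $i$ receives the letter of the matched position, with the outputs of the ends of $x$ of gap $i-1$ prepended to its string. Then (T1) holds, and so does (T3), because $Y=0$.

The ends of $y$ contribute the factor $s^{-t}$ to $w(\omega')$. Consider a kept position that absorbs the outputs of $m\ge1$ ends of $x$, and let $w_0$ be the product of the weights of the $m+1$ letters of $\omega$ involved. If $m=1$ and both letters are trivial, the new letter has weight $s^{-1}w_0$. Otherwise $s^{-m}w_0\le s^{-2}$. The new string has length at most $2m+1\le3m$, so the new letter has weight at least $(2q)^{-3m}s^{-m}w_0$. Altogether,
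\[
w(\omega)\le(2q)^{3t}s^{2t}\,w(\omega').
\]
Finally, $\omega'$ determines $\omega$ outside at most $2t$ known positions, and a legal script has $q+2$ possible letters at each of them. This proves (T2).
\end{proof}

\subsection{BCH Codes Within a Frame}

Fix a frame $z$ with $\Omega_z\ne\emptyset$, so that $|z|\le2n+1$. For each $x\in\Omega_z$, fix a legal script that produces $z$. Undoing this script turns $z$ into $x$ by insertions and deletions of single symbols, which we call the \emph{$x$-edits}. Between any two $x$-edits there are at least $D$ consecutive symbols of $z$ that are copied unchanged.

For an edit $e$, let $z^e$ be the string obtained from $z$ by applying $e$ alone. Let $\mathcal N$ be the set of all strings obtained from $z$ by one insertion or deletion. Then $|\mathcal N|\le(q+1)(2n+2)$. Define
\[
F(x)=\sum_{x\text{-edits }e}[z^e]\ \in\ \F_2^{\mathcal N},
\]
where $[z^e]$ is the unit vector indexed by $z^e$.

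\begin{lem}\label{lem:hamming}
If $x,y\in\Omega_z$ are confusable, then the Hamming distance between $F(x)$ and $F(y)$ is at least $1$ and at most $2t$.
\end{lem}

\begin{proof}
A \emph{window} is an interval of $L+1$ positions of $z$. It has a \emph{copy} in $x$ if no $x$-edit deletes one of its symbols or inserts a symbol between two of them. Copies in $y$ are defined in the same way. A window is \emph{clean} if it has copies in both words, and these copies are matched to each other position by position.

We first show that there is a clean window between any two $x$-edits. Take a stretch of $D$ symbols between them that is copied unchanged into $x$. It contains
\[
D-L=(2t+1)(L+1)+1
\]
windows. At most one $y$-edit lies inside the stretch, and it prevents at most $L+1$ of these windows from having a copy in $y$. Each of the $2t$ ends prevents at most $L+1$ of the copies in $x$ from being matched to consecutive positions of $y$. So some window has a copy in $y$, while its copy in $x$ is matched to an interval of $y$. That interval and the copy in $y$ spell the same string. They coincide because $y\in\Omega$, and hence the window is clean. By symmetry, there is also a clean window between any two $y$-edits.

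Cut $z$ after the first symbol of every clean window, and cut $x$ and $y$ at the corresponding places in the copies. This divides the three strings into corresponding pieces $z^{(j)},x^{(j)},y^{(j)}$. Each piece $z^{(j)}$ carries at most one $x$-edit and at most one $y$-edit, and these turn it into $x^{(j)}$ and $y^{(j)}$. Let $t_j$ be the total number of ends in $x^{(j)}$ and $y^{(j)}$. The matching respects the cuts, so deleting these ends makes the two pieces equal. Also, $\sum_jt_j=2t$.

Consider the contribution of the $j$th piece to $F(x)+F(y)$.
\begin{itemize}
\item If $x^{(j)}=y^{(j)}$, the piece has no edits, or two edits with the same result. It contributes zero.
\item If the piece has exactly one edit, it contributes one unit vector. The lengths of $x^{(j)}$ and $y^{(j)}$ differ, so $t_j\ge1$.
\item If the piece has two edits and $x^{(j)}\ne y^{(j)}$, it contributes two distinct unit vectors. The two lengths have the same parity, so $t_j$ is even. It is nonzero, and hence $t_j\ge2$.
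\end{itemize}
This proves the upper bound.

Since $x\ne y$, some piece has a nonzero contribution. It remains to show that different pieces cannot cancel. Let $e$ and $e'$ be edits in different pieces, and let $U$ be the part of $z$ strictly between them. Then $U$ contains a clean window. If $z^e=z^{e'}$, the edits are both insertions or both deletions. In either case $\alpha U=U\alpha'$ for some symbols $\alpha,\alpha'$, so all symbols of $U$ are equal. But a clean window is a substring of $x$ of length $L+1$, and it cannot be constant because $x\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:words}]
For every $N\ge1$ there is a binary linear code of length $N$ with at most $(2N)^t$ cosets and no nonzero word of weight at most $2t$, namely a shortened BCH code~\cite[Ch.~9]{MS}. Take $N=|\mathcal N|$, and choose a coset uniformly at random. By Lemma~\ref{lem:hamming}, the words $x\in\Omega_z$ for which $F(x)$ lies in this coset form a code. Together with Lemma~\ref{lem:word-transfer}, this shows that Proposition~\ref{prop:main} applies with $f=2$ and $K\lesssim n^t$.

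Take $a=t/2$. With $s=n^{1/4}$, the exponents of $n$ in the two terms of~\eqref{eq:main} are
\[
t+\frac t2+\frac12\cdot\frac t2=\frac{7t}4
\quad\text{and}\quad
2t-\frac12\cdot\frac t2=\frac{7t}4 .
\]
The theorem follows from $|\Omega|\ge q^n/2$ and $D=O(t\log n)$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that the Gilbert--Varshamov bound overestimates the optimal redundancy by a constant factor, both for codes in the Ulam metric and for deletion codes over a fixed alphabet. For fixed $t$, the coefficient of $\log n$ lies between $t$ and $47t/24$ in the first problem, and between $t$ and $7t/4$ in the second. Our results do not determine its value in either.

There are two sources of loss. In both problems, a frame must forbid many words outside its own code, particularly those in which an error has fallen next to a defect. For permutations, the configuration of Example~\ref{ex:shift} costs a further $\lfloor t/2\rfloor$ parity checks. It remains open to us whether these losses can be removed, and whether a constant-factor gain can be achieved with efficient encoding and decoding.

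\end{document}
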